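\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defin}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\MC}{{\mathcal M}_{\mathcal C}}
\newcommand{\X}{{\mathcal X}}
\newcommand{\Y}{{\mathcal Y}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\Un}{\operatorname{U}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\cyc}{\operatorname{cyc}}
\newcommand{\p}{\partial}
\begin{document}

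\title{Minimal Dynamics on the Moduli Spaces of Holed Spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a sphere with $n\ge4$ holes and let $\Gamma$ be its mapping class
group. Let $\MC$ be the moduli space of flat $\SU(r)$-connections on $M$ with
prescribed boundary holonomy $\mathcal C$. We prove that if the boundary
eigenvalues are multiplicatively independent, then every $\Gamma$-orbit is
dense in $\MC$, and the symplectic measure is the only invariant probability
measure. No relation between $n$ and $r$ is assumed. This proves the genus zero
conjecture of Previte and Xia in every rank, for all boundary values outside
countably many rational hyperplanes.
\end{abstract}
\maketitle

\section{Introduction}

Let $M$ be a sphere with $n\ge 4$ boundary circles, and let
$$
\pi=\pi_1(M)=\langle x_1,\dots,x_n : x_1x_2\cdots x_n=1\rangle
$$
be the standard presentation. Fix $r\ge2$ and conjugacy classes
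$\mathcal C=(c_1,\dots,c_n)$ in $\SU(r)$. The flat connections on $M$ with these
boundary holonomies form the relative character variety
$$
\MC=\{\rho\in\Hom(\pi,\SU(r)) : \rho(x_i)\in c_i,\ 1\le i\le n\}/\SU(r).
$$
The mapping class group $\Gamma$ of $M$, relative to $\p M$, acts on $\MC$ and
preserves the symplectic measure $\mu$.

For $\SU(2)$ and any surface, Goldman proved that the action is ergodic. He
conjectured the same for all compact groups \cite{Go1}. Ergodicity in positive
genus was then studied in \cite{Pi1,GLX}. Previte and Xia asked the finer
question of which individual orbits are dense. In positive genus their answer for
$\SU(2)$ is that dense image forces a dense orbit \cite{Pr1,Pr2}, and in
\cite{Pr2} they conjectured this for holed spheres as well. Some condition on
$\mathcal C$ is necessary, for they later found representations of the four-holed
sphere with dense image and finite orbit \cite{Pr3}.

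Much is now known in rank two. Orbit closures are studied in
\cite{Pr4,CL,GT,BFM}, and invariant measures in \cite{CDM1,BM}. In higher rank,
Landesman and Litt describe the finite orbits when the genus is large compared
with the rank \cite{LL}. Cantat, Dupont and Martin-Baillon treat the action of
$\operatorname{Aut}(F_n)$ when $n$ is large compared with the group \cite{CDM2}.
In this paper the surface is fixed and the rank is arbitrary.

\begin{defin}\label{def:nonres}
Write the eigenvalues of $c_i$ as $e^{2\pi\sqrt{-1}\,\alpha_{ij}}$, $1\le j\le r$.
The collection $\mathcal C$ is non-resonant if $1$ and the $n(r-1)$ numbers
$\alpha_{ij}$ with $j<r$ are linearly independent over $\Q$.
\end{defin}

Almost every $\mathcal C$ is non-resonant. For such $\mathcal C$, each $\rho$ is
irreducible and each $\rho(x_i)$ generates a dense subgroup of a maximal torus.
It follows that $\rho$ has dense image. The space $\MC$ is then either empty or a
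compact connected symplectic manifold \cite{AMM}, of dimension
$n(r^2-r)-2(r^2-1)$.

\begin{thm}\label{thm:main}
Let $n\ge4$ and $r\ge2$, and suppose that $\mathcal C$ is non-resonant. Then every
$\Gamma$-orbit is dense in $\MC$, and every $\Gamma$-invariant finite measure on
$\MC$ is a multiple of $\mu$. The same holds for each subgroup of finite index
in $\Gamma$.
\end{thm}

In particular, Goldman's conjecture holds for $\SU(r)$ in genus zero whenever
$\mathcal C$ is non-resonant. For $n=4$ the group $\Gamma$ acts through a free
group on two Dehn twists. So these two maps already act minimally on a manifold of
dimension $2(r-1)^2$. We do not treat resonant $\mathcal C$, where finite orbits
can occur, or surfaces of positive genus.

\subsection{Outline of the Proof}
A Dehn twist rotates the fibres of a torus fibration. If all the rotations were
irrational along an orbit closure, and the tori spanned the tangent space, then
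density would follow as in \cite{Pr2,GX}. The difficulty is to exclude orbits
trapped where this fails. For $\SU(2)$ that is done by a case analysis of
trigonometric equations, which is not available in higher rank.

Instead we let the boundary holonomy vary. The main step is
Theorem~\ref{thm:dominant}: an invariant algebraic set whose boundary values fill
an open set is the whole representation space. Its proof has three parts.

First, a complex structure on $M$ gives vector fields $\xi_h$ that move the
boundary values along straight lines. In the language of \cite{MS}, they change
the weights of a fixed parabolic bundle. Sections~\ref{sec:inv} and~\ref{sec:iso}
show that these fields are tangent to the invariant set. One estimate is
postponed to the Appendix. Second, the flow of $\xi_h$ can be aimed at boundary
values that no representation has, so it must run into reducible
representations. By induction the invariant set contains all abelian
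representations (Section~\ref{sec:dom}). Third, a Poisson bracket computation at
an abelian point shows that the set is everything (Section~\ref{sec:ab}).

Section~\ref{sec:end} uses the Galois action on $\pi$ to show that an exceptional
orbit with non-resonant boundary values would lie in such an invariant set. This
completes the proof.

Several ideas are borrowed. The convexity in Section~\ref{sec:inv} is Forni's
variational formula \cite{Fo}, and the subspace $U$ there is the analogue of the
Forni subspace of \cite{AEM}. The Hodge theory of the adjoint local system was
applied to mapping class group orbits in \cite{LL}. The Galois argument follows
Esnault and Kerz \cite{EK}.

\subsection{Some definitions}
It is convenient to work with $\Un(r)$ and its block diagonal subgroups
$L=\Un(r_1)\times\dots\times\Un(r_k)$. Let $T\subset L$ be the diagonal torus.
Write $R(L)=\Hom(\pi,L)$, a real algebraic variety, and let $\X(L)$ be the
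character variety of the complexification of $L$.

\begin{defin}
\mbox{}
\begin{enumerate}
\item A point $\rho\in R(L)$ is irreducible if each of its blocks is. It is regular
if, in each block, every $\rho(x_i)$ has distinct eigenvalues.
\item A subset of $R(L)$ is invariant if it is real algebraic and is preserved by
conjugation and by a subgroup of finite index in $\Gamma$.
\item The $n$-tuples of conjugacy classes of $L$ whose determinants have product
$1$ in each block form a space of dimension $nr-k$. An algebraic subset of $R(L)$
is dominant if its boundary classes fill a subset with non-empty interior.
\item A simple trace is a function $\tr\rho(\delta^m)$, taken in one block, where
$m\in\Z$ and $\delta$ is a simple loop, possibly peripheral.
\item The Dehn twist in $\delta$ is denoted $\tau_\delta$.
\end{enumerate}
\end{defin}

\section{The Moduli Spaces and Their Tangent Spaces}\label{sec:hodge}

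\subsection{Exponents and twists}
Let $\rho\in R(L)$ be regular. Exponents for $\rho$ are real diagonal matrices
$\alpha_1,\dots,\alpha_n$ with $\rho(x_i)$ conjugate in $L$ to
$\exp(2\pi\sqrt{-1}\,\alpha_i)$. We require that, in each block, the entries of
$\alpha_i$ decrease strictly and lie in an interval of length less than $1$. The
trace of $\sum\alpha_i$ on each block is an integer. Once these integers are
fixed, the exponents range over a convex open subset $\mathcal A$ of an affine
space of dimension $nr-k$. Let $\mathfrak a$ be the direction of this affine space.

Let $\M^\circ$ be the manifold of pairs $([\rho],\alpha)$ with $\rho$ irreducible
and $\alpha\in\mathcal A$. The map $\alpha:\M^\circ\to\mathcal A$ is a
$\Gamma$-invariant submersion with symplectic fibres. The tangent space of
$\M^\circ$ is $\widehat H=H^1(\pi,\mathfrak l_{\Ad\rho})$, where $\mathfrak l$ is
the Lie algebra of $L$. We put $H=\ker d\alpha$.

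Let $\delta$ be a non-peripheral simple loop such that $\rho(\delta)$ has distinct
eigenvalues. The torus centralizing $\rho(\delta)$ acts by conjugating $\rho$ on
one side of $\delta$. We call the orbit the twist torus of $\delta$. Its tangent
space is spanned by the Hamiltonian fields of the simple traces of $\delta$, and
$\tau_\delta$ acts on it as $\rho(\delta)^{\pm1}$ \cite{Go2,Go1}. Suppose that the
eigenvalues of $\rho(\delta)$ are multiplicatively independent. Then the orbit of
any non-zero power of $\tau_\delta$ is equidistributed in the twist torus. In
$\X(L)$ it is Zariski dense in the complex twist torus.

\subsection{The Hodge decomposition}
Let $X$ be a point of Teichm\"uller space. View it as the Riemann sphere punctured
at finite points $p_1,\dots,p_n$. We write a holomorphic form with values in
$\mathfrak l_\C$ as $\psi\,dz$, using flat unitary frames. Let $E$ be the space of
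square integrable holomorphic forms. Let $\F\supset E$ be the space of those with
$\psi=O(|z-p_j|^{-1})$ at each puncture. The residue
$\res_j\psi=\lim(z-p_j)\psi$ is diagonal in an eigenbasis of $\rho(x_j)$. We use
the following facts \cite{Zu,Ti}.
\begin{enumerate}
\item One has $H_\C=E\oplus\overline E$. As $X$ varies, this is a polarized
variation of Hodge structure of weight one. We write $J$ for its complex structure
on $H$ and $\|\cdot\|$ for the $L^2$ norm.
\item The space $\F$ embeds in $\widehat H_\C$ and varies holomorphically with $X$.
Moreover $\F\cap H_\C=E$, and $d\alpha=\res$ identifies $\F/E$ with
$\mathfrak a_\C$.
\end{enumerate}
Hence for $h\in\mathfrak a$ there is a unique real class $\xi_h\in\F$ with
$d\alpha(\xi_h)=h$. The eigenvalues of $\rho(x_j)$ stay distinct in each block, so
$\F$ depends real analytically on $\rho$. Thus, for fixed $X$, $\xi_h$ is a real
analytic vector field on $\M^\circ$.

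A class $v=\xi_h+u$ with $u\in H_\C$ has the harmonic representative
$\psi_v\,dz+\psi'_v\,d\bar z$, whose two terms have classes
\begin{equation}\label{eq:psi}
[\psi_v]=\tfrac12\xi_h+u^{1,0},\qquad [\psi'_v]=\tfrac12\xi_h+u^{0,1}.
\end{equation}
The harmonic representative of $\xi_h$ is orthogonal to those of $H$.

\subsection{Moving one puncture}
Fix $i$ and let $t=p_i$ move while the other punctures stay fixed. Then $t$ ranges
over an $(n-1)$-punctured sphere. Its universal cover maps holomorphically to
Teichm\"uller space, and we call it a pushing disc. The pushing discs through a
point span the tangent space there.

A cusp $t\to p_j$ pinches a simple loop $\delta$. It lifts to horodiscs, on which
we use the height $y=-\log|t-p_j|$. In the strip $0\le\arg(t-p_j)\le2\pi$ of a
horodisc, the surfaces are $O(y)$-quasiconformal to a fixed one. Therefore, in
the strip, the norms $\|\cdot\|$ differ from a fixed norm on $H$ by a factor
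$O(\sqrt y)$, uniformly in $\rho$.

Let $D$ be the Hodge connection on $E$ and $\overline E$. For a constant class $v$
put $B\psi_v=\p_t\psi'_v\in\overline E$. On $E$, the map $B$ is the second
fundamental form, and $[D_t,D_{\bar t}]=B^*B$.

Let $\Psi_v(z,t)$ be the primitive of the harmonic representative of $v$ on the
universal cover, normalized by
$$
\gamma^*\Psi_v=\Ad\rho(\gamma)\Psi_v+c(\gamma)\qquad(\gamma\in\pi).
$$
Here $c$ is a cocycle representing $v$ that does not depend on $t$. This
determines $\Psi_v$ up to the center of $\mathfrak l_\C$. Then $m_v=\p_t\Psi_v$ is
a single-valued section and $\p_{\bar z}m_v=B\psi_v$. Let $m_{v,j}$ be the limit at
$p_j$ of $m_v$ if $j\neq i$, and of $m_v+\psi_v$ if $j=i$. It commutes with
$\rho(x_j)$, so it is diagonal. Define a symmetric form on $\F$ by
$$
b(\psi,\psi_1)=\operatorname{Res}_{z=p_i}\tr(\psi\psi_1)\,dz .
$$
Stokes' theorem for $\tr(m_v\psi)\,dz$ gives, for $\psi\in\F$,
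\begin{equation}\label{eq:stokes}
b(\psi_v,\psi)=\sum_j\tr(m_{v,j}\res_j\psi)
+\frac1{2\pi\sqrt{-1}}\int\tr\big((B\psi_v)\,\psi\big)\,d\bar z\wedge dz .
\end{equation}
Every element of $\F$ is some $\psi_v$. By (\ref{eq:stokes}), $B$ is a well defined
map $\F\to\overline E$, and $B\psi=0$ if and only if $b(\psi,E)=0$.

\section{Invariant Submanifolds}\label{sec:inv}

In this section and the next, $O\subset\mathcal A$ is a ball and
$\Y\subset\alpha^{-1}(O)$ is a $\Gamma$-invariant real analytic submanifold. We
assume that $\alpha:\Y\to O$ is a proper surjective submersion. Let $\Y_\alpha$
denote its fibres, and let $W=T\Y\cap H$. Our goal is the following.

\begin{prop}\label{prop:tangent}
For every $X$ and every $h\in\mathfrak a$, the field $\xi_h$ is tangent to $\Y$.
\end{prop}

Write $\dot J$ for the derivative of $J$ at a point of Teichm\"uller space in a
real direction. These operators are symmetric and anticommute with $J$.
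Multiplying the direction by $\sqrt{-1}$ replaces $\dot J$ by $\pm J\dot J$. So
they are also the logarithmic derivatives of the metric on $H$.

\begin{lemma}\label{lem:volume}
The Riemannian volume density of $\Y_\alpha$ does not depend on $X$, and every
$\dot J$ preserves $W$.
\end{lemma}
\begin{proof}
Fix a point of $\Y_\alpha$ and a pushing disc. Let $e(t)$ be the logarithm of the
Gram determinant of a basis of $W$. Consider a geodesic in the symmetric space of
Euclidean metrics on $H$, with initial velocity the symmetric operator $A$. Along
it, the second derivative of this function is $\|\pr_{W^\perp}A|_W\|^2$. The period
map is holomorphic and Siegel space is totally geodesic. Hence $\Delta e$ is the
sum of two such terms, with $A=\dot J$ for the two real directions. In particular
$e$ is subharmonic.

The volume of $\Y_\alpha$ is an integral of the functions $\exp(e/2)$, so its
logarithm is subharmonic. By invariance it descends to the punctured sphere, and
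it is at most $O(\log y)$ in the cusps. It is therefore constant. So every
$\exp(e/2)$ is harmonic, which forces the subharmonic function $e$ to be constant.
Both claims follow.
\end{proof}

Thus $\Y_\alpha$ carries a $\Gamma$-invariant finite measure of full support. Also
$N=W^\perp\subset H$ does not depend on $X$.

Let $U\subset H$ be the common kernel of all $\dot J$ at all $X$, and let $V$ be the
span of their images. They are symplectic complements of each other. The subspace
$U$ is $J$-invariant, and $J$ is constant on it. So $H=U\oplus V$ orthogonally.

The span of all the spaces $\dot J(W)$ is $J$-invariant. Indeed, at a given $X$ the
operator $J\dot J$ is another $\dot J$, and $J_X-J_{X'}$ is an integral of
operators $\dot J$. The same holds for $N$. These two spans lie in $W$ and $N$ and
add up to $V$. Hence
$$
W=(W\cap V)\oplus(W\cap U),\qquad N=(N\cap V)\oplus(N\cap U),
$$
and $W\cap V$, $N\cap V$ are $J$-invariant. Put
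$$
W'=W\cap JW,\qquad N'=(W')^\perp\subset H .
$$
Both are $J$-invariant and independent of $X$, and $W'\supset W\cap V$.

Call a point of $\Y$ $\delta$-generic if the dimension of the centralizer of
$\rho(\delta)$ is minimal on its connected component. Such points are dense. The
closure of the $\tau_\delta$-orbit of such a point consists of $\delta$-generic
points.

\begin{lemma}\label{lem:liouville}
Let $u\ge0$ be a continuous $\Gamma$-invariant function of $(\rho,X)$, $\rho\in\Y$,
which is subharmonic on pushing discs. Suppose that on each horodisc, with loop
$\delta$, one has $u(\rho,\cdot)=o(y)$ uniformly for each $\delta$-generic $\rho$.
Then $u$ does not depend on $X$.
\end{lemma}
\begin{proof}
Over a compact part of the punctured sphere, $u$ is bounded, locally uniformly in
$\alpha$. By the Phragm\'en--Lindel\"of principle the same bound holds on each
horodisc for $\delta$-generic $\rho$, and by continuity for all $\rho$. The
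integral of $u^2$ over $\Y_\alpha$ is then a bounded subharmonic function on the
punctured sphere, hence constant. So $u^2$ is harmonic. As $u\ge0$ is subharmonic,
it is constant.
\end{proof}

\begin{lemma}\label{lem:s}
Let $v\in T\Y$ with $d\alpha(v)=h$. The $N$-component $s(h)$ of $v-\xi_h$ lies in
$N\cap U$ and does not depend on $X$. The derivatives of $\xi_h$ with respect to
$X$ lie in $W'$.
\end{lemma}
\begin{proof}
The vector $s(h)$ does not depend on the choice of $v$. By
Lemma~\ref{lem:growth}(1), its norm is $O(\sqrt y)$ on horodiscs at generic points.
Since $\F$ varies holomorphically, $(v-\xi_h)^{0,1}$ is a holomorphic section of
$H_\C/E=\overline E$.

Its component $\nu$ in $(N\cap V)^{0,1}$ satisfies
$\p_t\p_{\bar t}\|\nu\|^2=\|D_t\nu\|^2+\|B^*\nu\|^2$, and $\|\nu\|$ is subharmonic.
By Lemma~\ref{lem:liouville}, $\|\nu\|$ is constant. So $\nu$ is a constant class
of type $(0,1)$ for all $X$. It therefore lies in $U_\C$, and so it is zero.

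The $U$-component of $v-\xi_h$ is a holomorphic function with values in $(U,J)$.
Its projection to $N\cap U$ is harmonic, and has constant norm by
Lemma~\ref{lem:liouville}. So this projection is constant. The image of the
derivative of the $U$-component is thus a complex subspace of $W$. It lies in $W'$,
as does the whole $V$-component.
\end{proof}

\section{The Isometric Directions}\label{sec:iso}

To prove Proposition~\ref{prop:tangent} we must show that $s=0$. Fix $h_0$ and put
$\varphi=s(h_0)^{1,0}$. This is a smooth $\Gamma$-invariant field of classes along
$\Y$. It is independent of $X$, lies in $(N')^{1,0}$, and satisfies $B\varphi=0$.
We differentiate $\varphi$ along $\Y$ to obtain a commutator identity. We then show
that this identity forces $\varphi=0$.

Put
$$
v_h=\xi_h+s(h),\qquad
\mathcal T=\{v_h+u: h\in\mathfrak a,\ u\in W'\}\subset T\Y .
$$
By Lemma~\ref{lem:s}, $\mathcal T$ does not depend on $X$. For a constant
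$v\in\mathcal T_\C$, (\ref{eq:psi}) gives
\begin{equation}\label{eq:ww}
B\psi_v=\p_t\psi'_v\in(W')^{0,1},\qquad \p_{\bar t}\psi_v\in(W')^{1,0}.
\end{equation}

\subsection{The derivative of $\varphi$}
Fix a pushing disc. Let $f=\Psi_\varphi$, taken traceless in each block. It is
holomorphic in $(z,t)$ and smooth in $\rho$. We have $\varphi=\p_zf$, and we put
$\chi=\p_tf$.

Let $c$ be a cocycle representing $v\in T\Y_\C$. View $c$ as the tangent vector
$\dot\rho\rho^{-1}$ to $R(L)$, and let $\p_c$ be the corresponding derivative,
extended complex linearly. Set
$$
\dot\varphi_v=\p_c\varphi-[\Psi_v,\varphi],\qquad
\dot\chi_v=\p_c\chi-[\Psi_v,\chi].
$$
These are single-valued and depend only on $v$. Near a puncture, with
$\zeta=z-p_j$, the function $f$ is a convergent series in powers $\zeta^\lambda$,
$\lambda\ge0$. So $\dot\varphi_v=O(|\zeta|^{\epsilon-1})$ for some $\epsilon>0$.
Also $\dot\chi_v$ is bounded near $p_j$ for $j\ne i$, and
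$\dot\chi_v+\dot\varphi_v$ is bounded near $p_i$. Let
$$
S(v)=\pr_E\dot\varphi_v
$$
be the orthogonal projection to $E$.

For any smooth family $v(t)$, with total derivatives on both sides,
\begin{equation}\label{eq:DS}
D_tS(v(t))=\pr_E\big(\p_t\dot\varphi_{v(t)}-\p_z\dot\chi_{v(t)}\big).
\end{equation}
To see this, pair $\dot\varphi_{v(t)}$ with a holomorphic section of $E$ and
differentiate. The conjugate of that section is antiholomorphic in $(z,t)$, so the
$\p_z$ term integrates to boundary terms. Together with the term due to the motion
of $p_i$, these vanish by the bounds above.

\begin{lemma}\label{lem:parallel}
For constant $u\in W'_\C$, the section $S(u)$ is parallel. Moreover $S$ vanishes on
$W\cap V$.
\end{lemma}
\begin{proof}
Let $u(t)$ be a holomorphic section of $(W')^{1,0}$. Then $\Psi_{u(t)}$ may be
taken holomorphic in $(z,t)$. So $S(u(t))=\dot\varphi_{u(t)}$ is a holomorphic
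section of $E$. The section $\dot\chi_u$ is holomorphic in $z$. The residue theorem
for $\tr(\dot\chi_u\psi)\,dz$ gives $b(S(u),\psi)=0$ for $\psi\in E$, that is,
$BS(u)=0$. Hence the restriction $S_1$ of $S$ to $(W')^{1,0}$ is a holomorphic
bundle map, with
$$
\p_t\p_{\bar t}\|S_1\|^2=\|D_tS_1\|^2+\|S_1B^*\|^2 .
$$

Next let $u(t)$ be an antiholomorphic section of $(W')^{0,1}$. Then $\Psi_{u(t)}$
may be taken antiholomorphic in $(z,t)$, and (\ref{eq:DS}) gives $D_tS(u(t))=0$. So
the restriction $S_2$ of $S$ to $(W')^{0,1}$ is antiholomorphic, with
$$
\p_t\p_{\bar t}\|S_2\|^2=\|D_{\bar t}S_2\|^2+\|BS_2\|^2+\|S_2B\|^2 .
$$

In both cases $\log(1+\|S_j\|^2)$ is subharmonic. By Lemma~\ref{lem:growth}(2) it
is $O(\log y)$ on horodiscs at generic points. By Lemma~\ref{lem:liouville} it is
constant. So $S_1$ and $S_2$ are parallel, and $S_1B^*=0$, $S_2B=0$. This says that
$S(u)$ is parallel for constant $u$, and that $S$ kills every $\dot J(W')$. These
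spaces span $W\cap V$.
\end{proof}

\begin{lemma}\label{lem:commute}
Let $v\in\mathcal T_\C$ be constant. At any $t$ where $B\psi_v=0$, one has
\begin{equation}\label{eq:commute}
[\psi_v,\chi]=[m_v,\varphi].
\end{equation}
\end{lemma}
\begin{proof}
Write $\Psi_v=P+Q$, with $P$ holomorphic and $Q$ antiholomorphic in $z$. Their
cocycles $c_P(t)$, $c_Q(t)$ have constant sum. Put $w=B\psi_v$ and
$w'=\p_{\bar t}\psi_v$. Then $\p_tQ$ and $\p_{\bar t}P$ are primitives of $w$ and
$w'$. By (\ref{eq:ww}), all derivatives of $c_P$ are tangent to $\Y$. Define
$$
\Omega(P)=[\p_zP,\chi]-[\p_tP,\varphi]+\p_{\p_tc_P}\varphi .
$$
This is holomorphic in $z$. From the definitions,
\begin{equation}\label{eq:omega}
\p_t\dot\varphi_v-\p_z\dot\chi_v=[\psi_v,\chi]-[m_v,\varphi]
=\Omega(P)+\dot\varphi_w .
\end{equation}
The middle term is square integrable, because the residues of $\psi_v$ commute
with the limits of $\chi$. So $\Omega(P)\in E$, and by (\ref{eq:DS}),
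\begin{equation}\label{eq:omega2}
D_tS(v)=\Omega(P)+S(w).
\end{equation}

Since $\varphi$ and $\chi$ are holomorphic in $t$, we have
$\p_{\bar t}\Omega(P)=\Omega(\p_{\bar t}P)$. The last expression is
$\p_t\dot\varphi_{w'(t)}-\p_z\dot\chi_{w'(t)}$, so it equals $D_tS(w'(t))$.
Lemma~\ref{lem:parallel} now gives
$$
D_{\bar t}D_tS(v)=D_tS(w'(t))+D_{\bar t}S(w(t))=S(\p_tw'+\p_{\bar t}w)=0 ,
$$
because the class $\p_tw'+\p_{\bar t}w$ is $\p_t\p_{\bar t}v$.

By linearity we may suppose that $v$ is real. Write $v=v_h(t)+\omega(t)$ with
$\omega(t)\in W'$. By Lemma~\ref{lem:parallel}, $S(\omega)$ depends only on the
$U$-component $\omega_U$, through a parallel map. The function $\omega_U^{0,1}$ is
holomorphic in $t$, and $\omega_U^{1,0}$ is its conjugate. So the section
$\sigma=S(v_h(t))$ also satisfies $D_{\bar t}D_t\sigma=0$. The curvature formula
then gives
$$
\p_t\p_{\bar t}\|\sigma\|^2=\|D_t\sigma\|^2+\|D_{\bar t}\sigma\|^2+\|B\sigma\|^2 .
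$$
By the Cauchy--Schwarz inequality, $\|\sigma\|$ is subharmonic. It is a
$\Gamma$-invariant function of $(\rho,X)$. By Lemma~\ref{lem:growth}, both $S(v)$
and $\omega$ have norm $O(\sqrt y)$, and $S|_{W'}$ has constant norm. So
Lemma~\ref{lem:liouville} applies, and $D_t\sigma=0$.

Hence $D_tS(v)=S(\p_t\omega_U)$. By (\ref{eq:psi}), the $U$-component of $w$ is
$$
-\tfrac12\p_t\omega_U+\p_t\omega_U^{0,1}=\tfrac12\p_t\omega_U .
$$
Therefore $D_tS(v)=2S(w)$ for all constant $v\in\mathcal T_\C$. At a point where
$w=0$, equation (\ref{eq:omega2}) gives $\Omega(P)=0$, and (\ref{eq:omega}) gives
the claim.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:tangent}}
Suppose that $\varphi\ne0$ at some point of $\Y$, and fix $X$. At some puncture
$p_i$, the series for $f$ contains a power $\zeta^\lambda$ with $0<\lambda<1$.
Otherwise $\log|\varphi|$ would extend to a subharmonic function on $\C$ tending to
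$-\infty$. Use the pushing disc of this puncture through $X$.

By (\ref{eq:psi}), $\F$ is the direct sum of $\{\psi_v:v\in\mathcal T_\C\}$ and
$(N')^{1,0}$. The map $B$ sends these summands into $(W')^{0,1}$ and $(N')^{0,1}$.
By (\ref{eq:stokes}), the two summands are orthogonal for $b$. It follows that
\begin{equation}\label{eq:null}
b(\psi,\F)=0\qquad\text{if }\psi\in(N')^{1,0}\text{ and }B\psi=0 .
\end{equation}
This applies to $\varphi$. By (\ref{eq:stokes}), the limits $m_{\varphi,j}$ are
then all equal to one central element. It is zero because $f$ is traceless. So near
$p_i$, with $\zeta=z-t$,
$$
f=f_0+\sum_{\lambda>0}f_\lambda(t)\zeta^\lambda,\qquad
\chi+\varphi=\sum_{\lambda>0}f'_\lambda(t)\zeta^\lambda .
$$

Let $\lambda$ be the least positive exponent with $f_\lambda\not\equiv0$, and fix
$t$ with $f_\lambda(t)\neq0$. Since $\lambda<1$, the matrix $f_\lambda(t)$ is
off-diagonal in an eigenbasis of $\rho(x_i)$. Choose a non-zero entry $(j,l)$, and
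put
$$
\beta=\mathrm e_{jj}-\mathrm e_{ll},\qquad
\kappa=\frac{f'_\lambda(t)_{jl}}{\lambda f_\lambda(t)_{jl}} ,
$$
where $\mathrm e_{jj}$ is the elementary matrix. Choose $\psi_\beta\in\F$ with
residue $\beta$ at $p_i$ and residue zero elsewhere.

Let $v\in\mathcal T_\C$ with $B\psi_v=0$. Write (\ref{eq:commute}) as
$[\psi_v,\chi+\varphi]=[m_v+\psi_v,\varphi]$, and compare the $(j,l)$ entries of the
coefficients of $\zeta^{\lambda-1}$. This gives
$\tr(\beta m_{v,i})=\kappa\tr(\beta\res_i\psi_v)$. By (\ref{eq:stokes}), the left
side is $b(\psi_v,\psi_\beta)$. Together with (\ref{eq:null}) we obtain
$$
b(\psi,\psi_\beta)=\kappa\tr(\beta\res_i\psi)\qquad\text{for all }\psi\in\ker B .
$$

Now $\ker B$ is the common kernel of the functionals $b(\cdot,\psi_1)$,
$\psi_1\in E$. So we may change $\psi_\beta$ by an element of $E$ to make this
identity hold for all $\psi\in\F$. Then $B\psi_\beta=0$. Let $m$ be the
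corresponding section $m_v$, where $\psi_v=\psi_\beta$. It is holomorphic in $z$.
By (\ref{eq:stokes}), after subtracting a central element, $m$ tends to zero at
every puncture other than $p_i$. At $p_i$, the section $(z-p_i)m$ tends to
$-\beta$. Therefore
$$
(z-p_i)^2\tr(m^2)
$$
is a polynomial of degree at most $2$. It takes the value $2$ at $p_i$ and
vanishes at the other $n-1\ge3$ punctures. This is impossible. Hence $\varphi=0$
for every $h_0$, and $s=0$. \qed

\section{The Abelian Representations}\label{sec:ab}

Let $\mathfrak L$ be the Lie algebra of functions on $\X(L)$ generated by the simple
traces under the Goldman bracket. Let $L'\subset L$ be obtained by splitting one
block in two, possibly after a permutation of coordinates in that block.

\begin{prop}\label{prop:abelian}
Let $Z\subset\X(L)$ be an irreducible subvariety, preserved by a subgroup of finite
index in $\Gamma$, which properly contains the image of $\X(L')$. Then the
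Hamiltonian fields of $\mathfrak L$ are tangent to $Z$. At a general point of $Z$,
the differentials of $\mathfrak L$ span the cotangent space of $\X(L)$.
\end{prop}
\begin{proof}
The variety $Z$ contains a point $\rho_0\in\Hom(\pi,T)$ such that the diagonal
entries of $\rho_0(x_1),\dots,\rho_0(x_{n-1})$ are multiplicatively independent. For
each non-peripheral simple loop $\delta$, the eigenvalues of $\rho_0(\delta)$ are
independent. So the same is true at a very general point of $Z$. Hence $Z$ contains
the twist tori through such points, which proves the first claim.

\medskip\noindent{\sl Step 1: Coordinates.}
The eigenvalues of $\rho(x_1),\dots,\rho(x_{n-1})$ are Casimir functions. Let $\X_0$
be the germ at $\rho_0$ of their common level set. Normalize $\rho$ so that
$\rho(\delta)$ is diagonal, where $\delta=x_1x_2$. Then $\X_0$ is the germ of
$\Lambda/\!/T_\C$, where $\Lambda$ has the coordinates
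$$
a_{jk}=\rho(x_2)_{jk},\qquad b^m_{jk}=\rho(x_m)_{jk}\quad(3\le m\le n-1).
$$
Here $j\ne k$ lie in the same block. Thus $\Lambda=\bigoplus\Lambda_{jk}$, with
$\dim\Lambda_{jk}=n-2\ge2$.

By the cross-section theorem \cite{AMM}, the bracket on $\X_0$ is induced by a
$T$-invariant symplectic form on a neighborhood of $0$ in $\Lambda$. Its value at
$0$ pairs $\Lambda_{jk}$ perfectly with $\Lambda_{kj}$. Functions on the two sides
of $\delta$ commute. In particular $a_{jk}a_{kj}$ commutes with
$b^m_{jk}b^{m'}_{kj}$. So the $a$'s and the $b$'s are orthogonal for the constant
bracket.

Let $\mathcal P$ be the Poisson algebra of germs on $\X_0$ which are holomorphic
functions of finitely many elements of $\mathfrak L$. Let $\mathfrak p$ be the span
of their lowest order terms. It is a Lie algebra of $T$-invariant polynomials on
$\Lambda$ under the constant bracket.

\medskip\noindent{\sl Step 2: Quadratic and cubic terms.}
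The eigenvalues $\lambda_j$ of $\rho(\delta)$ lie in $\mathcal P$, and they generate
the twist torus action. So if an element of $\mathcal P$ is a finite sum of weight
vectors for this action, each summand lies in $\mathcal P$. The loops $x_2x_m$ and
$x_1x_m=\delta x_2^{-1}x_m$ are simple. Taking weight components of their traces
gives, for $j\ne k$,
$$
a_{jk}b^m_{kj}\in\mathcal P,\qquad \rho(x_2^{-1})_{jk}\,b^m_{kj}\in\mathcal P .
$$

The bilinear forms on $\Lambda_{jk}\times\Lambda_{kj}$ form a copy of
$\mathfrak{gl}_{n-2}$. The forms $a_{jk}b^m_{kj}$ and $a_{kj}b^m_{jk}$ are the
off-diagonal entries of its first row and column. So $\mathfrak p$ contains
$\mathfrak{sl}(\Lambda_{jk})$ for each pair $\{j,k\}$. In a block of size two,
$a_{jk}a_{kj}$ is a function of the traces of $x_1$, $x_2$, $\delta$ and their
powers. So there $\mathfrak p$ contains $\mathfrak{gl}(\Lambda_{jk})$.

Let $d_j$ be the diagonal entries of $\rho_0(x_2)$. The diagonal of $\rho(x_2)$
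differs from these by terms of order two. Therefore
$$
\big(d_jd_k\,\rho(x_2^{-1})_{jk}+a_{jk}\big)b^3_{kj}
=\sum_{l\ne j,k}d_l^{-1}a_{jl}a_{lk}b^3_{kj}+(\text{order}\ge4).
$$
The spaces of trilinear forms on $\Lambda_{jl}\times\Lambda_{lk}\times\Lambda_{kj}$,
for different $l$, are non-isomorphic irreducible modules over the sum of the
algebras $\mathfrak{sl}$. Hence $\mathfrak p$ contains all these trilinear forms.

\medskip\noindent{\sl Step 3: Spanning on the cone.}
Let $v\in\Lambda$ have all components $v_{jk}$ non-zero. Let $u$ be a tangent vector
at $v$ killed by $d\mathfrak p$. In a block of size at least three, $u$ preserves
each tensor $v_{jl}\otimes v_{lk}\otimes v_{kj}$. So $u_{jk}=\epsilon_{jk}v_{jk}$,
with $\epsilon_{jl}+\epsilon_{lk}+\epsilon_{kj}=0$. It also preserves the traceless
part of the rank one matrix $v_{jk}\otimes v_{kj}$, which is non-zero. So
$\epsilon_{jk}=-\epsilon_{kj}$. In a block of size two, $u$ preserves
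$v_{jk}\otimes v_{kj}$ itself. In all cases $u$ is tangent to the orbit of $T_\C$.
Thus $d\mathfrak p$ spans the cotangent space of $\Lambda/\!/T_\C$ at $v$.

\medskip\noindent{\sl Step 4: The tangent cone of $Z$.}
Let $\Lambda'\subset\Lambda$ be the block diagonal subspace for $L'$. Every
component of $Z\cap\X_0$ has dimension at least $\dim Z-(n-1)r$. This exceeds
$\dim\Lambda'/\!/T_\C$. The lowest order terms of the ideal of $Z\cap\X_0$ define a
cone in $\Lambda/\!/T_\C$, whose components satisfy the same bound. One component
$K$ contains $\Lambda'/\!/T_\C$, necessarily properly.

The reducible locus of $\Lambda/\!/T_\C$ is the union of the subvarieties analogous
to $\Lambda'/\!/T_\C$ for all splittings of one block, and none of these contains
another. So a general point $v$ of $K$ is irreducible. This means that the directed
graph $\{(j,k):v_{jk}\ne0\}$ is strongly connected on each block.

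The Hamiltonian fields of $\mathfrak p$ are tangent to $K$. If $v_{jl}\ne0$ and
$v_{lk}\neq0$, then some trilinear form has a field with non-zero component in
$\Lambda_{jk}$. So $v_{jk}$ cannot vanish identically on $K$. The graph is therefore
transitive, hence complete, and Step 3 applies at $v$.

There are points of $Z\cap\X_0$ tending to $\rho_0$ whose rescalings tend to $v$.
At these points $d\mathcal P$ spans the cotangent space of $\X_0$. Adding the
Casimir functions, $d\mathfrak L$ spans the cotangent space of $\X(L)$. This is a
Zariski open condition on $Z$.
\end{proof}

\begin{cor}\label{cor:span}
At a general point of $\X(\Un(r))$, the differentials of the simple traces span the
cotangent space.
\end{cor}
\begin{proof}
Their span has constant rank on a $\Gamma$-invariant Zariski open set. It is
preserved by the Dehn twists, hence generically by the twist tori. So it contains
$d\{f,g\}$ whenever it contains $dg$ and $f$ is a simple trace. It therefore
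contains $d\mathfrak L$. Apply Proposition~\ref{prop:abelian} to $Z=\X(\Un(r))$.
\end{proof}

\section{Dominant Invariant Sets}\label{sec:dom}

\begin{thm}\label{thm:dominant}
The only dominant invariant subset of $R(L)$ is $R(L)$.
\end{thm}
\begin{proof}
We use induction on $\dim L$. If $L=T$, a representation is determined by its
boundary classes, and the claim is clear. Let $L\ne T$, and let $Y$ be a dominant
invariant set of least dimension. We may take $Y$ irreducible. It suffices to show
that $Y=R(L)$.

Let $Y^*$ be the union of the finitely many $\Gamma$-translates of $Y$. Its singular
set is invariant and has smaller dimension, so it is not dominant. The reducible and
the non-regular representations are not dominant either. We now apply Sard's theorem
for semialgebraic maps \cite{BCR}. It gives a ball $O$ of exponents attained by $Y$,
over which $Y^*/L$ is a manifold $\Y$ as in Section~\ref{sec:inv}.

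Fix $X$. By Proposition~\ref{prop:tangent}, each $\xi_h$ is tangent to $Y/L$ over
$O$. Its integral curves are real analytic and $Y$ is algebraic. So an integral
curve starting in $Y/L$ over $O$ stays in $Y/L$ as long as it exists.

There is a point $\alpha^\infty\in\mathcal A$ near which there are no
representations. Indeed, in a block of size at least two, take
$\alpha_2,\dots,\alpha_n$ nearly scalar, and give $\alpha_1$ eigenvalues equally
spaced on the circle. For $\alpha\in O$, follow $\xi_h$ with
$h=\alpha^\infty-\alpha$ from a point of $Y$ over $\alpha$. The exponents move along
the segment from $\alpha$ to $\alpha^\infty$, which lies in $\mathcal A$. The curve
ceases to exist before time $1$. By compactness it accumulates at a reducible point
of $Y$.

Thus every segment from $O$ to $\alpha^\infty$ contains the exponents of a reducible
point of $Y$. These exponents therefore form a set of dimension at least $nr-k-1$.
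So for some $L'$ as in Section~\ref{sec:ab}, the invariant set $Y\cap R(L')$ is
dominant in $R(L')$. By induction, $Y\supset R(L')$.

Let $Z$ be the Zariski closure of the image of $Y$ in $\X(L)$. It satisfies the
hypotheses of Proposition~\ref{prop:abelian}. So at a general point, $TZ$ contains
all Hamiltonian vectors, and these span the kernel of $d\alpha$. Since $Y$ is
dominant, $d\alpha$ is onto on $TZ$. Hence $Z=\X(L)$, and $Y=R(L)$.
\end{proof}

\section{Non-resonant Boundary Holonomy}\label{sec:end}

Let $\mathbb T\subset(\C^*)^{nr}$ be the torus defined by the product of the
coordinates being $1$. Call $\rho\in R(\Un(r))$ non-resonant if its $nr$ boundary
eigenvalues generate a Zariski dense subgroup of $\mathbb T$. Suppose that
$\mathcal C$ is non-resonant. Twist by a sufficiently general character
$\pi\to\Un(1)$. This identifies $\MC$, equivariantly, with a fibre of
$R(\Un(r))/\Un(r)$ consisting of non-resonant representations. We use this
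identification from now on.

\subsection{The Galois action}
The \'etale fundamental group of the moduli space $M_{0,n}$ over $\Q$ is an
extension of $\operatorname{Gal}(\overline\Q/\Q)$ by the profinite completion
$\widehat\Gamma$ of the mapping class group of the punctured sphere. It acts on
$\widehat\pi$ by outer automorphisms. Let $\Theta$ be the group of all lifts of its
elements to automorphisms of $\widehat\pi$, and let
$\cyc:\Theta\to\widehat\Z^*$ be the cyclotomic character. We need two standard facts
\cite{IN}.
\begin{enumerate}
\item Each $\theta\in\Theta$ sends $x_i$ to a conjugate of $x_i^{\cyc(\theta)}$.
\item For each non-peripheral simple loop $\delta$ there is a subgroup
$\Theta_\delta$, mapping onto the Galois group, whose elements send $\delta$ to a
conjugate of $\delta^{\cyc(\theta)}$. It comes from a tangential base point at a
rational stable curve in which $\delta$ is pinched.
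\end{enumerate}
A representation of $\pi$ in $\GL_r(\overline\Z_\ell)$ extends to $\widehat\pi$. So
$\Theta$ acts on these representations. The action is $\ell$-adic analytic, as one
sees by extending the universal deformation of a residual representation to
$\widehat\pi$.

\begin{lemma}\label{lem:galois}
Let $Z\subset\Hom(\pi,\GL_r)$ be a closed subvariety defined over $\Q$. Suppose that
it is preserved by conjugation, by $\rho\mapsto(\rho^*)^{-1}$, and by a subgroup of
finite index in $\Gamma$. Suppose also that, for every $\ell$, the set
$Z(\overline\Z_\ell)$ is preserved by a subgroup of $\Theta$ on which $\cyc$ is
onto. If $Z$ contains a non-resonant unitary representation $\rho$, then
$Z=\Hom(\pi,\GL_r)$.
\end{lemma}
\begin{proof}
Let $Z_0$ be the set of regular points of $Z$. On it the boundary eigenvalues
locally define a map to $\mathbb T$. Let $Z_{q+1}\subset Z_q$ be the set where
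either $Z_q$ is singular, or the rank of the differential of this map on $Z_q$ is
not locally constant. The dimensions decrease, so $\rho\in Z_q\setminus Z_{q+1}$ for
some $q$. Let $Z'$ be the part of $Z_q\setminus Z_{q+1}$ where the rank equals the
rank $d$ at $\rho$. The given elements of $\Theta$ act analytically and raise the
eigenvalues to a unit power. So they preserve the integral points of $Z'$.

Let $A\subset\mathbb T$ be the Zariski closure of the eigenvalues of points of $Z'$,
in all orderings. It has pure dimension $d$. Choose $\ell$ and a finite extension of
$\Q_\ell$ such that each component of the smooth variety $Z'$ has a point over its
ring of integers. Such points are then Zariski dense. Their eigenvalues are units in
one finite extension. Let $\mathbb F$ be its residue field.

Choose an integer $e>1$ with $e\equiv1$ modulo $\ell(|\mathbb F|-1)$. Choose $\theta$
such that $\cyc(\theta)$ is $e$ at $\ell$ and $1$ at the other primes. Then $\theta$
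raises all these eigenvalues to the power $e$. So the $e$-th power map sends $A$ into
itself, and every component of $A$ is preperiodic under it. A preperiodic subvariety
of a torus is a torsion translate of a subtorus \cite{Hi}. As $\rho$ is non-resonant,
$A=\mathbb T$.

So the eigenvalue map of $Z'$ is a submersion at $\rho$. The unitary points form a
real form of $Z'$ near $\rho$. Hence $Z\cap R(\Un(r))$ is dominant, and
Theorem~\ref{thm:dominant} applies.
\end{proof}

\begin{cor}\label{cor:good}
Let $\mathcal C$ be non-resonant and let $[\rho]\in\MC$.
\begin{enumerate}
\item The Hamiltonian fields of the real and imaginary parts of the simple traces
span the tangent space of $\MC$ at $[\rho]$.
\item Let $\delta$ be a non-peripheral simple loop, and let $e\in\Z^r$ be non-zero.
Let $Z(\delta,e)$ be the set where the eigenvalues $\lambda_j$ of the image of
$\delta$, in some order, satisfy $\prod\lambda_j^{e_j}=1$. Then no subgroup of finite
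index in $\Gamma$ keeps $[\rho]$ inside $Z(\delta,e)$.
\end{enumerate}
\end{cor}
\begin{proof}
For (1), let $Z$ be the set where the differentials of the simple traces have rank
less than $\dim\X(\Un(r))$. It is proper by Corollary~\ref{cor:span}. By the two
facts above, $\Theta$ preserves the closure in $\widehat\pi$ of the set of conjugates
of powers of simple loops. At an integral point, the differential of the trace
depends continuously on the element of $\widehat\pi$. So $\Theta$ preserves
$Z(\overline\Z_\ell)$. By Lemma~\ref{lem:galois}, $\rho\notin Z$.

For (2), we may shrink the subgroup to a subgroup $\Gamma'$ whose closure is
characteristic in $\widehat\Gamma$. Let $Z$ be the set of points whose whole
$\Gamma'$-orbit lies in $Z(\delta,e)$. It is proper, as one sees at abelian points.
By continuity, at an integral point of $Z$ the relation holds along the orbit of the
closure of $\Gamma'$. The group $\Theta_\delta$ normalizes this closure and preserves
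the relation. So Lemma~\ref{lem:galois} applies again.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
Let $\Gamma_0\subset\Gamma$ have finite index. Call a point of $\MC$ irrational if it
lies in none of the countably many algebraic sets $Z(\delta,e)$. At such a point,
each twist torus is filled uniformly by a power of the Dehn twist lying in
$\Gamma_0$.

Let $K\subset\MC$ be a minimal non-empty closed $\Gamma_0$-invariant set. Suppose
that some $Z(\delta,e)$ contains a non-empty open subset of $K$. Then finitely many
translates of $Z(\delta,e)$ cover $K$. So an irreducible component of the Zariski
closure of $K$ lies in one translate. The stabilizer of this component has finite
index, contrary to Corollary~\ref{cor:good}(2). By Baire's theorem, the irrational
points are therefore dense in $K$.

Hence $K$ is preserved by the Hamiltonian flows of the real and imaginary parts of
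all simple traces. By Corollary~\ref{cor:good}(1), $K$ is open. Since $\MC$ is
connected, $K=\MC$. Every orbit closure contains a minimal set, so every orbit is
dense.

Now let $\nu$ be a $\Gamma_0$-invariant finite measure. Suppose that some
$Z(\delta,e)$ has positive measure. Choose in it an irreducible real algebraic subset
of positive measure and least dimension. Distinct translates of this subset meet in
null sets, so there are only finitely many of them. This again contradicts
Corollary~\ref{cor:good}(2). So $\nu$-almost every point is irrational.

Averaging over powers of the Dehn twists shows that $\nu$ is invariant under the same
Hamiltonian flows. These flows preserve $\mu$, and their fields span every tangent
space. In local coordinates, all first derivatives of the distribution $d\nu/d\mu$
therefore vanish. So $\nu$ is a multiple of $\mu$. \qed

\appendix
\section{The Growth Estimates}

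We keep the setting of Section~\ref{sec:inv}, and fix a Riemannian metric on $\Y$.

\begin{lemma}\label{lem:growth}
Fix a horodisc, with loop $\delta$, and a $\delta$-generic point of $\Y$. Let $\rho$
range over the closure of its $\tau_\delta$-orbit. Let $X$ range over the strip
$0\le\arg(t-p_j)\le2\pi$, and let $v$ range over the unit vectors of $T_\rho\Y$. Then,
uniformly,
\begin{enumerate}
\item $\|v-\xi_h\|=O(\sqrt y)$, where $h=d\alpha(v)$;
\item $\|S(v)\|=O(\sqrt y)$, for $\varphi$ and $S$ as in Section~\ref{sec:iso}.
\end{enumerate}
\end{lemma}

The translates of the strip by $\tau_\delta$ cover the horodisc. So for
$\Gamma$-invariant functions these estimates give bounds on the whole horodisc. The
proof of (1) does not use $\varphi$.

\begin{proof}
The surface $X$ is the union of two compact pieces $K_1,K_2$ of bounded geometry, a
cylinder of length $y+O(1)$ joining them, and half-infinite cylinders at the
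punctures. We call the joining cylinder the neck. As $\rho$ varies, its restrictions
to $K_1$ and $K_2$ are fixed up to conjugation. All constants below are uniform, by
compactness of the range of $\rho$.

Represent $v$ by a closed form $a_0$ that is bounded on $K_1\cup K_2$. On each
cylinder we take $a_0=\kappa\,d\vartheta$, where $\vartheta$ is the angle and $\kappa$
is a bounded flat section. The harmonic representative is $a=a_0+dq$, for a
single-valued section $q$ with $dq\in L^2$.

To bound $v-\xi_h$, pair it with a harmonic form $\eta\in H$. The result is the
pairing of $a_0$ with $\eta$. The cylinders at the punctures contribute nothing,
because $\eta$ has no periods there. The $L^2$ norm of $a_0$ on the rest is
$O(\sqrt y)$. This proves (1).

Next we estimate $q$. The form $a_0$ is coclosed on the cylinders and has no flux
through them. So $d^*a_0$ is bounded, is supported on $K_1\cup K_2$, and is orthogonal
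on each $K_l$ to the flat sections. The Poincar\'e inequality on the $K_l$ gives
$$
\|dq\|^2=-\langle d^*a_0,q\rangle=O(\|dq\|),
$$
so $\|dq\|=O(1)$. Thus $q$ is within $O(1)$ of a flat section on each $K_l$. By the
Cauchy--Schwarz inequality along the neck, these two flat sections differ by
$O(\sqrt y)$. Only central sections are flat on all of $X$. So, modulo the center,
$q=O(\sqrt y)$ in $L^2(K_1\cup K_2)$.

The class $\varphi$ has constant norm. It therefore restricts to zero on $\delta$,
since a non-zero period would make its norm grow like $\sqrt y$. This holds at every
point of $\Y$. Near a $\delta$-generic point the cohomology of $\delta$ has constant
rank. So we may write
$$
\varphi\,dz=\varphi_0+dg ,
$$
where $\varphi_0$ is a closed form supported on $K_1\cup K_2$, bounded together with
its derivatives in $\rho$. Here $g$ is a single-valued section, traceless in each
block, with $\|dg\|=O(1)$. On the cylinders $g$ is holomorphic. So it is a flat
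section plus Fourier modes that decay exponentially away from the ends, at a uniform
rate. The argument used for $q$ now shows that $g=O(1)$ everywhere.

Write $\Psi_v=\Psi_0+q$, with $d\Psi_0=a_0$. Then
$$
\dot\varphi_v\,dz=\big(\p_c\varphi_0-[\Psi_0,\varphi_0]\big)-[q,\varphi_0]+[a,g]
+d\big(\p_cg-[\Psi_v,g]\big).
$$
The last term is the differential of a bounded single-valued section, so it is
orthogonal to $E$. The first term is bounded and supported on $K_1\cup K_2$. The
second has norm $O(\sqrt y)$. In the third term, $[dq,g]$ has norm $O(1)$, and
$[a_0,g]$ has norm $O(\sqrt y)$ away from the punctures. On the cylinders at the
punctures the flat sections commute, so $[a_0,g]$ decays exponentially there. This
proves (2).
\end{proof}

\end{document}
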